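\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\bdry}{\partial}
\newcommand{\setm}{\smallsetminus}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\inte}{int}

\title{Essential secants determine the least degree of a knotted surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every knotted closed surface in space, of any genus, crosses
some line eight times, and that a torus knotted on the outside crosses some
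line ten times. This gives lower bounds of $8$ and $10$ for the degrees of
such algebraic surfaces, and explicit trefoils attain both. The bounds hold
in the complement of any topological plane in $\RP^3$. They settle three
conjectures and a question published by Kuperberg in 1994.
\end{abstract}

\maketitle

\section{Introduction}

How large must the degree of a polynomial be before its zero set can be
knotted? A surface of degree $d$ meets a general line at most $d$ times, so
one way to approach this problem is to show that knotting forces many
collinear points.

To be precise, call a closed surface in $\R^3$ knotted if one of the regions
into which it divides $\R^3\cup\{\infty\}$ has a fundamental group that is
not free. A connected surface is knotted exactly when it is not isotopic to
the standard surface of its genus. Knotted tori come in two kinds: a tube
around a knot, and the boundary of a ball with a knotted hole. The second
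kind is said to be knotted on the outside.

Pannwitz \cite{pann}, and later Morton and Mond \cite{mm}, found four
collinear points on every generic knotted curve. Kuperberg \cite{kup}
obtained such a quadrisecant for all nontrivial tame links in $\R^3$. His
motivation was our problem, and he deduced that the boundary of a knotted
solid torus, or of linked solid tori, has degree at least $8$. He conjectured
that both results remain true in $\RP^3$ when the link or surface misses a
topological plane, and that the bound $8$ also holds for tori knotted on the
outside \cite[Conjectures 6.1--6.3]{kup}. He also asked for the least degree
of a tube around a trefoil \cite[Question 6.5]{kup}.

Since then, Denne \cite{denne} has found quadrisecants of alternating type,
and Budney, Conant, Scannell and Sinha \cite{bcss} have computed the second
Conway coefficient by counting quadrisecants of long or closed knots. Viro
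\cite{viro} has used linking numbers to find lines meeting four curves in
$\RP^3$. (See \cite{survey} for a survey.) In the other direction, Bode and
Dennis \cite{bd} construct polynomials vanishing on any given link. As far as
we know, Kuperberg's problems have remained open, and his degree bound has
not been extended to surfaces of higher genus.

Our starting point is the work of Denne, Diao and Sullivan \cite{dds} on
ropelength. They develop Kuperberg's distinction between essential and
inessential secants, and their estimates rest on the fact that a moving
secant cannot change type until it runs into the knot
\cite[Theorem 7.1]{dds}. We apply this idea to all lines at once. An
essential secant with a given starting point is homotopically rigid, while an
inessential one can be discarded. As a result, loops with few essential
secants form a space of small homological dimension. The lines, however,
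carry a two-dimensional cohomology class with nonzero square. Some line must
therefore have many essential secants. The argument uses neither general
position nor the extreme points on which Kuperberg's proof depends.

We find that every knotted surface crosses some line eight times
(Theorem~\ref{thm:eight}). In particular, a compact nonsingular surface of
degree less than $8$ in $\R^3$ is determined up to isotopy by the genera and
nesting of its components. For tori knotted on the outside we get ten
crossings (Theorem~\ref{thm:ten}), two more than conjectured. We then write
down a trefoil tube of degree $8$ and a ball with a trefoil hole of degree
$10$, so neither bound can be improved.

The last section gives quadrisecants for projective links and for knotted
graphs. Kuperberg's one remaining conjecture, which concerns wild arcs, is
not addressed here.

\section{Definitions and lemmas}

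\begin{definition}
A \emph{topological plane} $\Pi\subset\RP^3$ is the image of a projective
plane under a homeomorphism of $\RP^3$. We fix one, and set
$$U:=\RP^3\setm\Pi,\qquad M:=\RP^3/\Pi=U\cup\{\infty\}.$$
Thus $M$ is a $3$--sphere. A \emph{line} always means a straight projective
line. When $\Pi$ is the plane at infinity, $U$ is $\R^3$ with its usual
lines.
\end{definition}

\begin{definition}
A \emph{surface} is a compact, locally flat $2$--manifold $S\subset U$
without boundary, not necessarily connected. Its \emph{regions} are the
closures of the components of $M\setm S$. We call $S$ \emph{knotted} if the
fundamental group of some region is not free. (The trivial group counts as
free.) A torus is \emph{knotted on the outside} if the region containing
$\infty$ is a solid torus whose core is a nontrivial knot.
\end{definition}

We may triangulate $M$ so that $S$ is a subcomplex \cite{moise}, and we do
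all $3$--manifold topology in this piecewise linear structure, which need
have no relation to the lines. The loop theorem, sphere theorem and prime
decomposition can be found in Hempel's book \cite{hempel}. The following
standard fact justifies our definition.

\begin{lemma}\label{lem:standard}
If $S$ is not knotted, it is determined up to an orientation-preserving
homeomorphism of $(M,\infty)$ by the genera of its components and the way
they are nested.
\end{lemma}

\begin{proof}
The prime summands of a region are irreducible and have free groups, so they
are handlebodies \cite[Theorem 5.2]{hempel}. There is one for each boundary
component. Cut these summands off along disjoint spheres, leaving a punctured
$3$--sphere in each region. Every component of $S$ now lies in its own
twice-punctured $3$--sphere, as a Heegaard surface separating the punctures.
By Waldhausen's theorem \cite{wald}, that piece is determined by the genus.
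The pieces are reassembled along spheres according to the nesting.
\end{proof}

\begin{definition}
A line \emph{crosses $S$ at least $2k$ times} if it contains $2k$ points, in
cyclic order, whose images in $M$ lie alternately in $\inte R$ and in
$M\setm R$, for some region $R$.
\end{definition}

\begin{lemma}\label{lem:degree}
Such a line meets $S$ in at least $2k$ components, and any nonzero
homogeneous polynomial vanishing on $S$ has degree at least $2k$.
\end{lemma}

\begin{proof}
Each of the $2k$ open arcs between consecutive points meets $\bdry R$, which
is a union of components of $S$. The same holds for all nearby lines, and the
polynomial cannot vanish identically on all of these.
\end{proof}

The boundary of a knotted region may be compressible, so we need to locate
the part of the region where the knotting lies.

\begin{definition}
Let $X\subset M$ be a compact connected $3$--manifold with boundary. A
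\emph{nucleus} of $X$ is a compact $3$--manifold $X_0\subset\inte X$, perhaps
disconnected, with two properties. Each component of $\bdry X_0$ is
$\pi_1$--injective in $X_0$, and the \emph{shell} $C:=\overline{X\setm X_0}$
consists of a collar $\bdry X_0\times[0,1]$ with $1$--handles attached to its
outer boundary. We set $V:=\overline{M\setm X_0}$, so that $M=X\cup V$ and
$C=X\cap V$.
\end{definition}

A nucleus always exists: compress $\bdry X$ into $X$ as often as possible,
apply the loop theorem, and remove a collar. We can move it so that its
interior contains any chosen point of $\inte X$. It remains a nucleus if we
enlarge $X$ by an outer collar.

\begin{lemma}\label{lem:shell}
Suppose $\pi_1X$ is not free, and let $X_0$ be a nucleus.
\begin{enumerate}
\item Some component $F$ of $\bdry X_0$ has positive genus. There is a
retraction $r\colon C\to F$ which is constant on the other components of
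$\bdry X_0$.
\item On each component of $C$, the map $\pi_1C\to\pi_1X$ is injective.
\item On each component of $C$, the map $\pi_1C\to\pi_1V$ has free kernel.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\bdry X_0$ consisted of spheres, the components of $X_0$ would be simply
connected, and $\pi_1X$ would be free. To define $r$, project
$F\times[0,1]$ to $F$, send the rest of the collar to a point, and extend
over the $1$--handles using paths in $F$.

The second statement is van Kampen's theorem, since $X$ is obtained by gluing
$X_0$ and $C$ along surfaces which are $\pi_1$--injective in both.

For the third, the group of a component of $C$ is the free product of a free
group and the groups of certain components of $\bdry X_0=\bdry V$. For such a
component $F'$ of positive genus, the kernel of $H_1(F';\Q)\to H_1(V;\Q)$ is
isotropic for the intersection form. Hence $\pi_1F'$ has infinite image in
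$\pi_1V$. Our kernel thus meets each conjugate of $\pi_1F'$ in a subgroup of
infinite index. That subgroup is the group of a noncompact surface, so it is
free. The Kurosh subgroup theorem now shows that the whole kernel is free.
\end{proof}

\section{Lines as loops}

A line in $\R^3$ closes up to a loop based at $\infty$. A projective line may
meet a topological plane many times, so in general we must say where the loop
starts and which parts of the line it follows.

View $S^3$ as the unit quaternions and $S^2$ as the imaginary ones. Let
$\Sigma\subset S^3$ be the preimage of $\Pi$. It is the image of a great
sphere under a homeomorphism commuting with the antipodal map. Thus $\Sigma$
bounds two open balls $U_+$ and $U_-$, each projecting homeomorphically to
$U$. The antipodal map exchanges these balls, preserves the orientation of
$S^3$, and reverses that of $\Sigma$. Let $c\colon S^3\to M$ be the
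continuous map which is the projection on $U_+$ and sends everything else to
$\infty$.

\begin{definition}
For $(p,v)\in\Sigma\times S^2$, the \emph{linear loop} $\gamma_{p,v}$ is
$$\gamma_{p,v}(t):=c\big(pe^{\pi tv}\big),\qquad 0\le t\le1.$$
\end{definition}

The path $pe^{\pi tv}$ is half a great circle from $p$ to $-p$, and its
projection runs once around a line. The loop $\gamma_{p,v}$ is based at
$\infty$, and it agrees with this projection whenever it is not at $\infty$.

We write $\Omega Z$ for the space of based loops in a space $Z$. The homology
of $\Omega S^3$ is classical (see Bott and Samelson \cite{bs}). What we need
is that the linear loops detect it in degree four.

\begin{proposition}\label{pr:lines}
Let $\phi\colon(M,\infty)\to(Z,*)$ be a map with $\phi_*[M]\ne0$ in
$H_3(Z;\Q)$. If a subspace $O\subset\Omega Z$ contains all the loops
$\phi\circ\gamma_{p,v}$, then $H_4(O;\Q)\ne0$.
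\end{proposition}

\begin{proof}
Choose $\omega\in H^3(Z;\Q)$ taking the value $1$ on $\phi_*[M]$. Pull it
back by the evaluation map $O\times S^1\to Z$ and take the slant product with
$[S^1]$. We get a class $u\in H^2(O;\Q)$, whose value on a $2$--cycle of
loops is the value of $\omega$ on the $3$--cycle they sweep out. We claim
that the pullback of $u$ to $\Sigma\times S^2$ takes the value $\pm1$ on each
factor. Its square then takes the value $\pm2$ on the fundamental class, so
$u^2\ne0$, as required.

The value on either factor is the degree over $U_+$ of the corresponding
family of half circles. For fixed $p$, the map $(v,t)\mapsto pe^{\pi tv}$ is
a homeomorphism from $S^2\times(0,1)$ to $S^3\setm\{\pm p\}$, so this degree
is $\pm1$.

For fixed $v$, the map $h(p,t):=pe^{\pi tv}$ sends the fundamental class of
$\Sigma\times[0,1]$ to a class
$$d_+[\,\overline U_+]+d_-[\,\overline U_-]\in H_3(S^3,\Sigma).$$
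At $t=0$ it is the identity of $\Sigma$, and at $t=1$ it is the antipodal
map, which has degree $-1$ on $\Sigma$. Taking boundaries gives
$d_+-d_-=\pm2$. The symmetry $h(-p,t)=-h(p,t)$ reverses the orientation of
the domain and preserves that of $S^3$, so $d_-=-d_+$. Hence $d_+=\pm1$.
\end{proof}

\section{Aspherical models}

It is convenient to replace $M$ by a space built from pieces without higher
homotopy groups.

\begin{definition}
Let $X'\leftarrow C'\to V'$ be cellular maps of finite complexes whose
components are aspherical. Suppose that, on the fundamental group of each
component of $C'$, the map to $X'$ is injective and the map to $V'$ has free
kernel. The double mapping cylinder
$$Z:=X'\cup\big(C'\times[0,1]\big)\cup V',$$
with a basepoint $*$ in $X'$ or in $V'$, is called a \emph{model}. It is a
\emph{prime model} if $X'$ is the exterior of a nontrivial prime knot, $C'$
is its boundary, $V'$ is the complementary solid torus, and $*\in V'$.

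A map $\phi\colon(M,\infty)\to(Z,*)$ is \emph{admissible} if $\phi_*[M]\ne0$
in $H_3(Z;\Q)$ and $\phi$ sends a neighborhood of $\infty$ into $X'\cup V'$.
\end{definition}

\begin{lemma}\label{lem:model}
Suppose $\pi_1X$ is not free, and $X_0$ is a nucleus whose shell misses
$\infty$. Then there is an admissible map $\phi$ to a model with
$$\phi^{-1}(X')=X_0,\qquad \phi^{-1}(V')=\overline{M\setm X}.$$
\end{lemma}

\begin{proof}
Let $Y$ be any of $X$, $C$ and $V$. Each component of $Y$ is a connected sum
of irreducible manifolds with boundary. These are aspherical by the sphere
theorem, so their wedge is a finite aspherical complex with the same
fundamental group. Using mapping cylinders, we embed $Y$ in a finite complex
$Y'$ with aspherical components, without changing $\pi_0$ or $\pi_1$. Any map
from $Y$ to a complex with aspherical components extends over $Y'$. In
particular the inclusions of $C$ extend to cellular maps $C'\to X'$ and
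$C'\to V'$. By Lemma~\ref{lem:shell}, these define a model.

Choose a continuous $\rho\colon C\to[0,1]$ with $\rho^{-1}(0)=\bdry X_0$ and
$\rho^{-1}(1)=\bdry X$. Let $\phi$ be $y\mapsto(y,\rho(y))$ on $C$, the
inclusion into $X'$ on $X_0$, and the inclusion into $V'$ on
$\overline{M\setm X}$. Set $*:=\phi(\infty)$.

The Mayer--Vietoris boundary map $H_3(Z)\to H_2(C')$ sends $\phi_*[M]$ to
$\pm[\bdry X_0]$. The retraction $r$ of Lemma~\ref{lem:shell} extends over
$C'$, since $F$ is aspherical, and it sends this class to $\pm[F]$. So
$\phi_*[M]$ is rationally nonzero.
\end{proof}

\begin{lemma}\label{lem:primemodel}
Let $S$ be a torus knotted on the outside, and let $R$ be the region not
containing $\infty$. There is an admissible map $\phi$ to a prime model with
$\phi^{-1}(X')\subset\inte R$ and $\phi^{-1}(V')\subset M\setm R$.
\end{lemma}

\begin{proof}
Take a bicollar $S\times[0,1]$ of $S$ missing $\infty$. On one side of it
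lies a solid torus $V'\ni\infty$, and on the other the exterior $X_0$ of a
knot $K_1\#K_2$, where $K_1$ is nontrivial and prime and $K_2$ may be
trivial. So $X_0$ is the union of the exteriors $X_1$ and $X_2$ of these
knots along a meridional annulus.

There is a map from $X_2$ to the exterior of an unknot which is a
homeomorphism on the boundary, preserving meridian and longitude: send a
thickened Seifert surface to a thickened disk, and the rest of $X_2$ to the
remaining ball. Together with the identity of $X_1$, this maps $X_0$ to a
copy $X'$ of the exterior of $K_1$, by a meridian-preserving homeomorphism on
the boundary. Extend by the identity on the bicollar and on $V'$. The result
is a map of degree one to a prime model with $C'=S$.
\end{proof}

We pass to a prime knot in order to use the following well-known property.

\begin{lemma}\label{lem:free}
Let $G$ be the group of a nontrivial prime knot, with peripheral subgroup $A$
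and meridian $\mu\in A$. Then $\langle\mu\rangle$ acts freely on the set of
cosets $gA\ne A$.
\end{lemma}

\begin{proof}
Let $N$ be the piece of the torus decomposition of the knot exterior which
contains the boundary. Since the knot is prime, $N$ is hyperbolic, a torus
knot exterior or a cable space \cite[Lemma VI.3.4]{js}, \cite{thurston}. In
the last two cases $N$ is Seifert fibered over an orbifold admitting a cusped
hyperbolic structure, and a regular fiber on the boundary meets the meridian
once.

The cosets of $A$ index the boundary planes of the universal cover. Suppose
that $\mu^m$, with $m\ne0$, preserves a boundary plane $T_1$ besides the
plane $T_0$ stabilized by $A$. It preserves the lift $\widetilde N$ of $N$
containing $T_0$. So it also preserves the boundary plane of $\widetilde N$
which equals $T_1$ or separates $T_0$ from $T_1$.

If $N$ is hyperbolic, this is impossible, since a parabolic isometry fixes
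only one point at infinity. If $N$ is Seifert fibered, the same reasoning
shows that $\mu^m$ is trivial in the orbifold group. Then it is a power of
the fiber, which is again impossible.
\end{proof}

\section{Essential secants of a loop}

Fix a model $Z$. It is covered by the open sets $Z_X:=Z\setm V'$ and
$Z_V:=Z\setm X'$, which meet in $Z_C:=C'\times(0,1)$. These three sets are
homotopy equivalent to $X'$, $V'$ and $C'$. The reader may think of $Z_X$ as
the complement of a knot and $Z_V$ as a thin tube around it. We give
$\Omega Z$ the uniform metric coming from some metric on $Z$.

\begin{definition}
An \emph{$n$--subdivision} of a loop $\gamma\in\Omega Z$ is a sequence
$$0<t_1<\dots<t_{2n}<1$$
cutting $\gamma$ into $2n+1$ \emph{pieces} which lie alternately in $Z_X$ and
$Z_V$. The first and last pieces lie in whichever of these contains $*$. The
pieces assigned to $Z_V$ are \emph{passes}. Those assigned to $Z_X$, apart
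from the first and last pieces, are \emph{secants}.

A secant is \emph{inessential} if it is homotopic in $Z_X$, with endpoints
fixed, to a path in $Z_C$. Otherwise it is \emph{essential}. The
\emph{weight} of an $n$--subdivision is $n$ minus the number of inessential
secants.
\end{definition}

Every loop has a subdivision, by compactness. If $*\in V'$, the weight is the
number of essential secants. If $*\in X'$ and $n\ge1$, it is one more than
this, so an essential quadrisecant of a knot should be pictured as having
weight four.

\begin{remark}
In \cite{kup,dds}, a secant of a knot is inessential if it can be pushed onto
one of the two arcs joining its endpoints. We allow it to be pushed onto any
path near the knot. This version makes sense when the knot is replaced by a
surface.
\end{remark}

The type of a secant is unchanged by a homotopy in $Z_X$ during which its
endpoints stay in $Z_C$. Since $Z$ is a finite complex, any secant is joined
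by such homotopies to all sufficiently close ones. Thus the pairs
$(\gamma,t)$, with $t$ an $n$--subdivision of $\gamma$, form an open subset
of $\Omega Z\times\R^{2n}$, on which the type of each secant is locally
constant.

\begin{definition}
A piece is \emph{idle} if it lies in $Z_C$, and a subdivision with no idle
piece is \emph{reduced}. A \emph{transit} of $\gamma$ is a component $(a,b)$
of $\gamma^{-1}(Z_C)$ such that one of $\gamma(a)$, $\gamma(b)$ lies in $X'$
and the other in $V'$.
\end{definition}

Note that the first and last pieces are never idle.

\begin{lemma}\label{lem:reduce}
Let $t$ be an $n$--subdivision of $\gamma$.
\begin{enumerate}
\item If $t$ is not reduced, $\gamma$ has an $(n-1)$--subdivision of no
greater weight.
\item If $t$ is reduced, $\gamma$ has exactly $2n$ transits and has no
$m$--subdivision with $m<n$. Its $n$--subdivisions form a convex subset of
$\R^{2n}$, and all have the same weight.
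\end{enumerate}
\end{lemma}

\begin{proof}
For the first statement, merge an idle piece with its two neighbors. We must
check that the number of inessential secants drops by at most one. This is
clear unless the idle piece is a pass between two inessential secants. But in
that case the merged secant is itself inessential.

Now let $t$ be reduced. Its pieces meet $X'$ and $V'$ alternately, so there
are at least $2n$ transits. Any subdivision must have a point in each
transit. Hence there are exactly $2n$ transits, and no subdivision has fewer
points. Conversely, between consecutive transits the loop meets only one of
$X'$ and $V'$, and likewise before the first and after the last. So any
choice of one point from each transit is a subdivision. The $n$--subdivisions
therefore form a product of intervals, on which the locally constant weight
is constant.
\end{proof}

We can now state the rigidity of secants, and compare it with the freedom
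available to passes. For $z\in Z_X$, let $Y_X(z)$ be the space of paths in
$Z_X$ which start at $z$ and end in $Z_C$. Define $Y_V(z)$ for $z\in Z_V$,
and $Y_C(z)$ for $z\in Z_C$, in the same way. The last of these is
contractible.

\begin{lemma}\label{lem:rigid}
Each component of $Y_X(z)$ is weakly contractible. For $z\in Z_C$, the
inessential secants form the one component containing $Y_C(z)$. Each
component of $Y_V(z)$ is weakly equivalent to a graph.
\end{lemma}

\begin{proof}
These spaces are homotopy fibers of the inclusions of $Z_C$ into $Z_X$ and
$Z_V$. By the long exact homotopy sequence, their components are aspherical,
and the fundamental group of each is the kernel of $\pi_1C'\to\pi_1X'$ or
$\pi_1C'\to\pi_1V'$ on some component of $C'$. By the definition of a model,
this kernel is trivial in the first case and free in the second. Finally, a
secant is inessential exactly when it can be deformed within $Y_X(z)$ to the
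constant path.
\end{proof}

\section{Loops with few essential secants}

Let $\Omega^k\subset\Omega Z$ be the open set of loops having a subdivision
of weight at most $k$. We will bound its homology by filtering it according
to the number of pieces. This is a homotopical version of the length
filtration of an amalgamated product. For knots, related spaces of broken
paths appear in the work of Cieliebak, Ekholm, Latschev and Ng \cite{celn}.
The idea of detecting knottedness by a two-dimensional class also appears in
Eisermann's work on knot quandles \cite{eis}.

\begin{definition}
For a pair of spaces, we write $\hd(B,B_0)\le d$ if $H_j(B,B_0;L)=0$ for all
$j>d$ and all local coefficient systems $L$ on $B$. We write
$\hd(B,B_0)=-\infty$ if these groups vanish for all $j$.
\end{definition}

Let $E\to B$ be a fibration, $E_0\subset E$ an open subfibration, and
$B_0\subset B$ an open set. If $\hd(B,B_0)\le d$ and every fiber pair
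$(Y,Y_0)$ has $\hd(Y,Y_0)\le e$, then
\begin{equation}\label{eq:serre}
\hd\big(E,\,E_0\cup E|_{B_0}\big)\le d+e.
\end{equation}
Indeed, the relative Serre spectral sequence converges to the homology of
this pair, and has $E^2$ term $H_i\big(B,B_0;\mathcal H_j(Y,Y_0;L)\big)$.
(See \cite[Chapter XIII]{gw}.) Here $d$ or $e$ may be $-\infty$.

Now let $E_n$ be the open set of pairs $(\gamma,t)$ in which $t$ is an
$n$--subdivision of $\gamma$ of weight at most $k$. Let $D_n\subset E_n$ be
the open subset where $t$ is not reduced.

\begin{lemma}\label{lem:chains}
For any model and all $n,k\ge0$, we have $\hd(E_n,D_n)\le k$. For a prime
model and $k\ge1$, we have $\hd(E_n,D_n)\le k-1$.
\end{lemma}

\begin{proof}
For $n=0$ we have the loop space of an aspherical space, whose components are
weakly contractible. So let $n\ge1$.

Reparametrize each piece linearly by $[0,1]$. This identifies $E_n$ with the
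product of an open simplex, which we may ignore, and a space of chains of
$2n+1$ paths. That space is a disjoint union of open parts, according to
which of the secants are essential. Fix one part.

We build a chain in this part one piece at a time. Let $B^i$ be the space of
possible choices for the first $i$ pieces, with the prescribed types, and let
$B^i_0$ be the open subset where one of them is idle. Then $B^{i+1}\to B^i$
is a fibration, being pulled back from a path fibration. The chains whose new
piece is idle form an open subfibration, and $B^{i+1}_0$ is its union with
the preimage of $B^i_0$. Suppose the first $i$ pieces end at $z$. By
Lemma~\ref{lem:rigid}, the fiber pair is as follows.
\begin{itemize}
\item For the first piece it is $(Y_V(*),\emptyset)$, with $\hd\le1$, or
$(Y_X(*),\emptyset)$, with $\hd\le0$.
\item For a pass other than the first or last piece it is
$(Y_V(z),Y_C(z))$, with $\hd\le1$.
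\item For an essential secant it is a union of weakly contractible
components, relative to the empty set, with $\hd\le0$.
\item For an inessential secant it is a pair of weakly contractible spaces,
with $\hd=-\infty$.
\item For the last piece it is the space of paths from $z$ to $*$ in $Z_X$ or
$Z_V$, relative to the empty set. By asphericity, $\hd\le0$.
\end{itemize}
Apply \eqref{eq:serre} repeatedly. A part with an inessential secant has no
relative homology at all. If instead all secants are essential, the weight is
$n$, so $n\le k$. Wherever the basepoint lies, there are exactly $n$ passes
other than the last piece. This part therefore has $\hd\le n\le k$.

For a prime model we can save one dimension in this last case. The first
piece is now a pass, and $B^1=Y_V(*)$ is the homotopy fiber of the inclusion
of a torus into a solid torus. It is weakly equivalent to a circle, along
which the end of the pass travels once around the meridian $\mu$. The second
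piece is an essential secant. The components of the fiber of $B^2\to B^1$ are
thus indexed by the cosets $gA\ne A$, and the monodromy is left
multiplication by $\mu^{\pm1}$. By Lemma~\ref{lem:free} this action is free,
so every component of $B^2$ is weakly contractible. Also $B^2_0$ is empty.
Starting the induction from $B^2$, we get $\hd\le n-1\le k-1$.
\end{proof}

It remains to forget the subdivisions.

\begin{theorem}\label{thm:dim}
For any model, $H_j(\Omega^k;\Q)=0$ when $j>k$. For a prime model and
$k\ge1$, this holds also when $j=k$.
\end{theorem}

\begin{proof}
Let $W_n$ be the set of loops having an $m$--subdivision of weight at most
$k$ for some $m\le n$, with $W_{-1}:=\emptyset$. These open sets increase to
$\Omega^k$. By Lemma~\ref{lem:chains}, it is enough to show that the
projection
$$(E_n,D_n)\to(W_n,W_{n-1})$$
is an isomorphism on homology.

The set $T:=W_n\setm W_{n-1}$ is closed in $W_n$. By Lemma~\ref{lem:reduce},
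its preimage is exactly $E_n\setm D_n$, and the fiber over each $\gamma\in T$
is nonempty and convex. Since $E_n$ is open, there are locally constant
sections. A partition of unity gives a continuous map
$s\colon T\to\R^{2n}$ with $(\gamma,s(\gamma))\in E_n$. Extend $s$
continuously to $W_n$ by Tietze's theorem, and put
\begin{align*}
O&:=\{\gamma\in W_n:(\gamma,s(\gamma))\in E_n\},\\
\widetilde O&:=\{(\gamma,t)\in E_n:
   \{\gamma\}\times[t,s(\gamma)]\subset E_n\},
\end{align*}
where $[t,s(\gamma)]$ is the straight segment. These are open neighborhoods
of $T$ and of $E_n\setm D_n$, respectively. By excision we may replace our
projection by
$$(\widetilde O,\widetilde O\cap D_n)\to(O,O\setm T).$$
Sliding $t$ along the segment to $s(\gamma)$ shows that this is a homotopy
equivalence of pairs.
\end{proof}

\section{Main results}

Comparing Theorem~\ref{thm:dim} with Proposition~\ref{pr:lines} produces the
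lines we want.

\begin{proposition}\label{pr:ess}
Let $\phi$ be an admissible map to a model. Then some line contains eight
points, in cyclic order, whose images in $M$ lie alternately in
$\phi^{-1}(X')$ and $\phi^{-1}(V')$. For a prime model, some line contains
ten such points.
\end{proposition}

\begin{proof}
Since $H_4(\Omega^3;\Q)=0$, some loop $\phi\circ\gamma_{p,v}$ lies outside
$\Omega^3$. All its subdivisions have weight at least $4$. By
Lemma~\ref{lem:reduce} it has a reduced $n$--subdivision with $n\ge4$, and
hence at least eight transits. For a prime model, $H_4(\Omega^4;\Q)=0$, and
in the same way we get a loop with at least ten transits.

At the initial times of successive transits, the loop lies alternately in
$X'$ and $V'$. At these times $\gamma_{p,v}$ is in the closure of
$\phi^{-1}(Z_C)$, so by admissibility it is not at $\infty$. It therefore
agrees there with the projection of $pe^{\pi tv}$, which runs once around a
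line.
\end{proof}

\begin{theorem}\label{thm:eight}
Any knotted surface in $\R^3$, or in the complement of a topological plane in
$\RP^3$, is crossed at least eight times by some line.
\end{theorem}

\begin{proof}
Let $R$ be a region whose group is not free. Choose a nucleus $X_0$ of $R$,
with $\infty\in\inte X_0$ in case $\infty\in R$. Let $X$ be the union of $R$
and a thin outer collar missing $\infty$. Then $X_0$ is a nucleus of $X$
whose shell misses $\infty$. Lemma~\ref{lem:model} and
Proposition~\ref{pr:ess} give eight points on a line, lying alternately in
$X_0\subset\inte R$ and in $\overline{M\setm X}\subset M\setm R$.
\end{proof}

\begin{theorem}\label{thm:ten}
In the same setting, any torus knotted on the outside is crossed at least ten
times by some line.
\end{theorem}

\begin{proof}
Apply Proposition~\ref{pr:ess} to the map from Lemma~\ref{lem:primemodel}.
\end{proof}

Together with Lemma~\ref{lem:degree}, these theorems give:

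\begin{corollary}\label{cor:degree}
If a real algebraic surface in $\R^3$ or $\RP^3$ contains a knotted surface
disjoint from a topological plane, then its degree is at least $8$. If that
surface is a torus knotted on the outside, the degree is at least $10$.
\end{corollary}

The group of a link is free only when the link is trivial, so the boundary of
a nontrivially linked collection of solid tori is knotted. The corollary thus
proves Conjectures 6.2 and 6.3 of \cite{kup}. With Lemma~\ref{lem:standard},
it also shows that compact nonsingular surfaces of degree less than $8$ in
$\R^3$ are classified up to isotopy by genera and nesting.

Kuperberg observed that degree $8$ is attained by two linked quartic tori. We
now attain both bounds with a single torus, and so answer his Question 6.5.

\begin{theorem}\label{thm:sharp}
The least degree of a polynomial on $\R^3$ whose zero set bounds a tubular
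neighborhood of a trefoil is $8$. The least degree of one whose zero set is a
torus knotted on the outside is $10$.
\end{theorem}

\begin{proof}
Only the examples remain to be given. On $\R^3$ consider the complex-valued
polynomials
$$w:=x+iy,\qquad \eta:=\tfrac14\big(5-x^2-y^2\big)+iz,$$
which together embed $\R^3$ in $\C^2$. Let $K$ be the familiar trigonometric
curve
$$w=\zeta-2\zeta^{-2},\qquad z=\operatorname{Im}\zeta^3,\qquad|\zeta|=1.$$
Along $K$ we have $|w|^2=5-4\operatorname{Re}\zeta^3$, so $\eta=\zeta^3$ and
$\zeta=w/(1-2\bar\eta)$. Thus $K$ is smoothly embedded in the torus of
revolution $|\eta|=1$. The angular coordinates $\arg w$ and $\arg\eta$ of
this torus wind $-2$ and $3$ times along $K$, so $K$ is a trefoil.

Define $\Psi\colon\C^2\to\R\times\C$ by
$$\Psi(w,\eta):=\big(\,|\eta|^2-1,\ \
     w^3-\eta+6-12\bar\eta+8\bar\eta^2\,\big).$$
When $|\eta|=1$, the second component equals $w^3-\eta(1-2\bar\eta)^3$. It
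vanishes exactly when $w/(1-2\bar\eta)$ is a cube root of $\eta$. Hence the
zero set of $\Psi$ is exactly $K$. Since $w$ and $\eta$ are nonzero there,
$\Psi$ is a submersion along $K$, and the kernel of its differential is the
tangent line of $K$.

The restriction $f$ of $|\Psi|^2$ to $\R^3$ is therefore a nonnegative
polynomial of degree $8$ which vanishes exactly on $K$, with Hessian positive
definite on each normal plane. It is proper, because $|\eta|$ is. By the
Morse--Bott lemma, for small $\eps>0$ the surface $f=\eps$ is nonsingular and
bounds a tubular neighborhood of $K$.

For the second example, let $a$ be a point of $K$ farthest from the origin.
Then distance from $-a$ has a unique, nondegenerate global maximum on $K$, at
$a$. Let $B$ be an open ball around $-a$ of radius slightly less than $2|a|$.
The part of $K$ outside $B$ is a single arc on which this distance has one
critical point, so the arc is unknotted in the ball $M\setm B$. Hence
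$B\setm K$ has the homotopy type of the trefoil exterior.

Write $B=\{q>0\}$ with $q$ quadratic. The polynomial $qf$ has degree $10$. It
is positive exactly on $B\setm K$, which it maps properly to $(0,\infty)$.
Like any polynomial, it has finitely many critical values. So for small
$\eps>0$ the set $R:=\{qf\ge\eps\}$ is a compact smooth manifold and a
deformation retract of $B\setm K$. Since $R$ is connected and $H_2(R)=0$,
Alexander duality shows that $\bdry R$ is connected. Since
$\chi(\bdry R)=2\chi(R)=0$, it is a torus. Every torus in $M$ bounds a solid
torus, but $\pi_1R$ is the trefoil group. Thus the surface $qf=\eps$ is
knotted on the outside.
\end{proof}

By Lemma~\ref{lem:degree}, these examples also show that the numbers in
Theorems \ref{thm:eight} and~\ref{thm:ten} are the best possible.

\section{Quadrisecants of projective links and graphs}

Nothing in our argument requires the surface to bound solid tori, so we can
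shrink it onto a graph as easily as onto a link. A finite graph in $U$ is
\emph{tame} if it is a subcomplex of some triangulation of $M$.

\begin{theorem}\label{thm:graph}
Let $\Gamma\subset U$ be a tame finite graph such that $\pi_1(M\setm\Gamma)$
is not free. Then some line meets $\Gamma$ in at least four components.
\end{theorem}

\begin{proof}
Let $N_1\supset N_2\supset\cdots$ be concentric regular neighborhoods of
$\Gamma$ in $U$, with intersection $\Gamma$. The manifolds
$X_j:=\overline{M\setm N_j}$ differ only by collars. Choose a nucleus $X_0$
of $X_1$ with $\infty$ in its interior; it is a nucleus of every $X_j$. By
Lemma~\ref{lem:model} and Proposition~\ref{pr:ess}, for each $j$ some line
has eight points lying alternately in $X_0$ and in $N_j$.

Pass to a subsequence along which the oriented lines and the points converge
in $\RP^3$. The limit points are weakly in cyclic order, and lie alternately
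in the preimage of $X_0$ and in $\Gamma$. These are disjoint compact sets, so
consecutive points stay apart. The four points of $\Gamma$ are thus separated
from one another, along the limit line, by points outside $\Gamma$.
\end{proof}

For links this is Conjecture 6.1 of \cite{kup}, in the tame setting of that
paper:

\begin{corollary}
A nontrivial tame link in $\RP^3$ which misses a topological plane has a
quadrisecant.
\end{corollary}

Scharlemann and Thompson \cite{st} proved that a tame, abstractly planar
graph in $S^3$ lies on an embedded sphere if and only if the complement of
each of its subgraphs has free fundamental group. Applying
Theorem~\ref{thm:graph} to a suitable subgraph, we get:

\begin{corollary}
If a tame, abstractly planar graph in $\R^3$ cannot be moved into a plane by
an ambient isotopy, then some subgraph meets a line in at least four
components.
\end{corollary}

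This applies, for instance, to Kinoshita's $\Theta$--curve. Its three cycles
are all unknotted, so the quadrisecant theorems for knots say nothing about
it.

Finally, the topological plane cannot simply be dropped from our hypotheses.
Thin tubes around two skew lines in $\RP^3$ are bounded by a pair of
quadrics. Together these form a surface of degree $4$, although the region
between them has fundamental group $\mathbb Z^2$. We do not know which
regions with nonfree group can occur for projective surfaces of degree $5$,
$6$ or $7$.

\end{document}
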